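\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\AC}{\mathcal A_{\rm C}}
\newcommand{\AS}{\mathcal A_{\rm S}}

\title[Quantisation of real magic angles]{Quantisation of real magic angles in the scalar and chiral models of flat bands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the quantisation rule for large real magic parameters in the chiral model of twisted bilayer graphene with the Bistritzer--MacDonald potential. They are simple and equal to $(n-\frac12)\gamma+\OO(1/n)$, where $\gamma$ is given by an explicit integral; numerically, $\gamma\approx1.514$. In the scalar model we show that double flat bands and double Dirac points alternate at the odd and even multiples of $\gamma$, with the same error. We also prove the rule obtained heuristically by Dyatlov--Zeng--Zworski for a potential with a real phase.
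\end{abstract}

\maketitle

\section{Introduction}

The chiral model of twisted bilayer graphene \cite{BM,TKV} has exactly flat bands at special, {\em magic}, values of a parameter $\alpha$, which is proportional to the inverse of the twisting angle. This paper determines the asymptotic location of the real magic $\alpha$'s, in that model and in the scalar model of \cite{GZ,DZZ}. The two operators are
\[
D(\alpha)=\begin{pmatrix}2D_{\bar z}&\alpha U(z)\\ \alpha U(-z)&2D_{\bar z}\end{pmatrix},\qquad
P(\alpha,k)=(2D_{\bar z}+k)^2-\alpha^2U(z)U(-z),
\]
where $D_{\bar z}=-i\partial_{\bar z}$. With $\omega=e^{2\pi i/3}$, $\Lambda=\mathbb Z+\omega\mathbb Z$, $K=\frac43\pi$ and $\langle z,k\rangle=\Re z\bar k$, the potential satisfies
\begin{equation}\label{eq:U}
U(z+c)=e^{i\langle c,K\rangle}U(z),\ \ c\in\Lambda,\qquad U(\omega z)=\omega U(z),\qquad \overline{U(\bar z)}=-U(-z).
\end{equation}
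The physical example is the Bistritzer--MacDonald potential
\[
U_{\rm BM}(z)=-iKU_0(z,\bar z),\qquad U_0(z,w):=\sum_{l=0}^2\omega^le^{iK(\bar\omega^lz+\omega^lw)/2}.
\]

We let $P(\alpha,k)$ act on $\Lambda$-periodic functions, and $D(\alpha)+k$ on functions satisfying $\psi(z+c)=\diag(e^{-i\langle c,K\rangle},e^{i\langle c,K\rangle})\psi(z)$. In either model $\alpha$ is magic if the kernel is nontrivial for every $k\in\CC$, and it has {\em multiplicity} $m$ if the kernel has dimension $m$ for every $k$. The magic sets of the scalar and chiral models are denoted by $\AS$ and $\AC$.

Dyatlov--Zeng--Zworski \cite[Theorem 1]{DZZ} proved a trichotomy for the scalar model: the bands at zero energy are flat for $\alpha\in\AS$, form a double Dirac cone for $\alpha$ in a discrete set $\mathcal B$, and touch tangentially otherwise. For $\alpha\neq0$, we have $\alpha\in\mathcal B$ exactly when $\alpha\notin\AS$ and $\dim\ker P(\alpha,0)=2$ \cite[Proposition 1]{DZZ}. Our results say where each of the three cases occurs for large $\alpha$ near the real axis.

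\subsection{Quantisation condition for the Bistritzer--MacDonald potential}

Tarnopolsky, Kruchkov and Vishwanath \cite{TKV} found numerically that consecutive positive elements of $\AC$ differ by about $\frac32$. The computations in \cite{BEWZ} refined this to about $1.515$, and \cite[\S1.1]{DZZ} reports twice that spacing, with multiplicity two, for $\AS$. Proving the rule is Open Problem 1 in \cite{Zw}; physical arguments for it were proposed in \cite{RGMN,NN}. On the rigorous side, the first real magic $\alpha$ exists and is simple \cite{WL,BHZ}, and trace formulas show that $\AC\subset\CC$ is infinite \cite{BHZ} (see \cite{Ze} for recent work on traces). To our knowledge it was not known, for any potential, that there are infinitely many {\em real} magic $\alpha$'s.

To state the result, put $\tau=e^{\pi i/3}$ and $z_S=\frac12+\frac{i}{2\sqrt3}$, and let $\wp$ be the Weierstrass function of $\Lambda$. We define
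\begin{equation}\label{eq:gamma}
\begin{gathered}
S(z):=\frac{2\pi}3\int_0^1\sqrt{U_0(z,w)U_0(-z,-w)}\,dw,\\
\frac1\gamma:=\frac{3|\wp'(z_S)|}{\pi^2}\int_0^1\frac{\Im S(\tau r)}{\wp(r)}\,dr ,
\end{gathered}
\end{equation}
with the principal branch of the root (see Lemma \ref{l:prog}).

\begin{theo}\label{t:1}
Let $U=U_{\rm BM}$. Then $0<\gamma<\infty$, and for every $T>0$ there is $C_T$ such that all the elements of $\AC$, $\AS$ and $\mathcal B$ in
\[
\Omega_T:=\{\alpha\in\CC:\Re\alpha>C_T,\ |\Im\alpha|<T\}
\]
are real. They form three sequences, with exactly one term for each large integer $n$:
\begin{equation}\label{eq:main}
\begin{aligned}
\AC:&\quad (n-\tfrac12)\gamma+\OO(1/n),&&\text{of multiplicity one},\\
\AS:&\quad (2n-1)\gamma+\OO(1/n),&&\text{of multiplicity two},\\
\mathcal B:&\quad 2n\gamma+\OO(1/n).
\end{aligned}
\end{equation}
\end{theo}

An approximate evaluation of \eqref{eq:gamma}, which is not used in the proofs, gives $\gamma\approx1.514$. Here is a comparison with the computed positive elements $\alpha_n$ of $\AC$, taken from \cite{TKV,NN}:
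\begin{center}
\begin{tabular}{c|ccccccc}
$n$&3&4&5&6&7&8&9\\ \hline
$\alpha_n$&3.751&5.276&6.795&8.313&9.829&11.345&12.861\\
$1.514\,(n-\frac12)$&3.785&5.299&6.813&8.327&9.841&11.355&12.869
\end{tabular}
\end{center}

\subsection{A potential with a real phase}

As a more accessible case, \cite{DZZ} considered $U=i\overline{U_{\rm BM}}^{\,2}$, for which the eikonal equation has a global real solution. Theorem 2 of that paper, supported there by a heuristic argument and by numerics, asserts that the real elements of $\AS$ are double and have asymptotic spacing $\frac14$. We prove the following.

\begin{theo}\label{t:2}
For $U=i\overline{U_{\rm BM}}^{\,2}$ the conclusions of Theorem \ref{t:1} hold with $\gamma=\frac18$, and with $o(1)$ in place of $\OO(1/n)$.
\end{theo}

Both theorems are asymptotic. They say nothing about the number or the multiplicities of the finitely many positive magic $\alpha$'s below $C_T$. In particular, the multiplicity assertion of \cite[Theorem 2]{DZZ} is obtained for all but finitely many $\alpha$'s.

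In \S\ref{s:rev} we reduce both theorems to the construction of two symmetric meromorphic solutions. We use the theta function argument of \cite{TKV} and, as in the local analysis of \cite{DZZ}, we treat $\bar z$ as an independent variable $w$. For $U_{\rm BM}$ we apply WKB analysis in $w$ along the edges of the triangular lattice (\S\S\ref{s:geo},\ref{s:wkb}); organising Wronskians by a triangulation is in the spirit of \cite{GMN}. The dependence on $z$ is then governed by a Riemann--Hilbert problem, which is solved in \S\ref{s:quant}. The normalising factor and the local model used there come from the steepest descent method of Deift--Zhou \cite{DZ,De}. Theorem \ref{t:2} is proved in \S\ref{s:real}, independently of \S\S\ref{s:geo}--\ref{s:quant}.

\medskip\noindent{\sc Notation.} The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, and $\mathbb H$ is the open upper half-plane. The letters $C$ and $\delta$ denote large and small positive constants, which may depend on $T$. Unless stated otherwise, asymptotic statements refer to $\alpha\to\infty$ in $\Omega_T$.

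\section{Review of the two models}\label{s:rev}

\subsection{Complexification and symmetries}

For either potential let $U(z,w)$ be the entire function with $U(z,\bar z)=U(z)$, and put $q(z,w):=-\frac14U(z,w)U(-z,-w)$. Let $\alpha\ne0$. The equation $D(\alpha)\psi=0$, and the equation $P(\alpha,0)u=0$ written for $\psi=(u,\alpha^{-1}\partial_{\bar z}u)^t$, are restrictions to $w=\bar z$ of
\begin{equation}\label{eq:ode}
\partial_w\psi=\alpha\begin{pmatrix}0&a\\b&0\end{pmatrix}\psi,\qquad
(a,b)=\begin{cases}-\frac i2(U(z,w),U(-z,-w))&\text{(chiral)},\\ (1,q)&\text{(scalar)}.\end{cases}
\end{equation}
In both cases $ab=q$. Let $\Psi(z,w)$ be the entire fundamental matrix with $\Psi(z,0)=I$. The solutions of the original equation on an open set are $\Psi(z,\bar z)p(z)$ with $p$ holomorphic. We identify them with $\psi(z,w)=\Psi(z,w)p(z)$, and by zeros and poles of $\psi$ we mean those of $p$. The Wronskian $\Wr(\psi,\tilde\psi)=\det(\psi,\tilde\psi)$ is a holomorphic function of $z$ alone.

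By \eqref{eq:U}, solutions are preserved by
\[
\mathscr L_c\psi(z,w):=M_c\psi(z-c,w-\bar c),\ \ c\in\Lambda,\qquad \mathscr C\psi(z,w):=M\psi(\bar\tau z,\tau w),
\]
where
\[
\begin{aligned}
M_c&=\diag(e^{-i\langle c,K\rangle},e^{i\langle c,K\rangle}),&M&=\bar\tau\sigma_2&&\text{(chiral)},\\
M_c&=I,&M&=\diag(1,\tau)&&\text{(scalar)}.
\end{aligned}
\]
We have $\mathscr C^6=I$ and $\mathscr C\mathscr L_c=\mathscr L_{\tau c}\mathscr C$, so this is an action of the group $\mathbb G$ of motions $gz=\tau^jz+c$. Since $\det M=\tau$ in both models,
\begin{equation}\label{eq:cov}
\Wr(g\psi,g\tilde\psi)(gz)=\tau^j\Wr(\psi,\tilde\psi)(z).
\end{equation}
The quadratic differential $q\,dw^2$ is $\mathbb G$-invariant. Finally, $\psi\mapsto\overline{\psi(\bar z,\bar w)}$, followed by $\sigma_1$ in the chiral model, changes $\alpha$ to $\bar\alpha$. Hence $\AC$, $\AS$ and $\mathcal B$ are invariant under conjugation.

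\subsection{Meromorphic solutions and magic alphas}

We call solutions $\psi_\pm$ on $\CC\setminus\Lambda$ an {\em adapted pair} if they have poles of order at most two and
\[
\mathscr L_c\psi_\pm=\psi_\pm,\qquad\mathscr C\psi_\pm=\pm\psi_\pm,\qquad\Wr(\psi_+,\psi_-)\not\equiv0.
\]
We recall that $\wp(\tau z)=-\tau\wp(z)$, and that the zeros of $\wp$ are simple and lie at $\pm z_S+\Lambda$.

\begin{prop}\label{p:pair}
Suppose that $\psi_\pm$ is an adapted pair. In the chiral model, $\alpha\in\AC$ if and only if one of $\psi_\pm$ vanishes at $z_S$, and the multiplicity is then one. In the scalar model, $\alpha\in\AS$ if and only if $\psi_+$ vanishes at $z_S$, and the multiplicity is then two; $\alpha\in\mathcal B$ if and only if $\psi_-$ vanishes at $z_S$.
\end{prop}

\begin{proof}
If $\psi_\pm(z,0)=z^{-n}(e+\OO(z))$ with $e\neq0$, then $\tau^nMe=\pm e$. As $n\le2$, the poles are at most simple in the chiral model, and $\psi_+$ has no pole in the scalar model. Thus $\Wr(\psi_+,\psi_-)$ is elliptic with at most a double pole, and by \eqref{eq:cov} it is a multiple of $\wp$. We normalise it to be $\wp$.

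It follows that both poles are exactly simple in the chiral model, and that $\psi_+$ does not vanish at $0$ in the scalar model. Moreover at most one of $\psi_\pm$ has zeros. If it does, it has a simple zero at each of $\pm z_S$ and no others.

A pole-free solution $\psi$ invariant under all $\mathscr L_c$ satisfies
\[
\wp\,\psi=\Wr(\psi,\psi_-)\psi_+-\Wr(\psi,\psi_+)\psi_- .
\]
The two Wronskians are elliptic. They are therefore constant, except that in the scalar model the first one lies in the span of $1$ and $\wp$. Now $\psi_+/\wp$, $\psi_-/\wp$ and $\psi_+$ lie in different eigenspaces of $\mathscr C$. Hence the kernel at $k=0$ is spanned by those of them which have no poles.

The kernel at a general $k$ corresponds to solutions with $\mathscr L_c\psi=e^{-i\langle c,k\rangle}\psi$. Suppose that an element $\psi_0$ of the kernel at $k=0$ has exactly $m$ zeros in $\CC/\Lambda$, all simple. The function $\Wr(\psi,\psi_0)$ is bounded and entire, so it vanishes if $m\geq1$ or if $k$ is not in the dual lattice. Then $\psi$ is a meromorphic multiple of $\psi_0$, and the Riemann--Roch theorem shows that the kernel has dimension $m$.

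In the scalar model we apply this to $\psi_0=\psi_+$, for which $m\in\{0,2\}$. In the chiral model either the kernel at $k=0$ is trivial, or we can take for $\psi_0$ one of $\psi_\pm/\wp$, whose only zero is a simple one at $0$.
\end{proof}

The remaining sections prove the following.

\begin{prop}\label{p:main}
If $C_T$ is large, then for $\alpha\in\Omega_T$ there is an adapted pair. There are holomorphic functions $d_\pm$ on $\Omega_T$ such that $\psi_\pm$ vanishes at $z_S$ if and only if $d_\pm(\alpha)=0$, and
\[
d_\pm(\alpha)=\pm1+\varkappa e^{-\pi i\alpha/\gamma}+o(1),\qquad \varkappa=1\ \text{ (scalar)},\quad\varkappa=i\ \text{ (chiral)}.
\]
For $U=U_{\rm BM}$ the error is $\OO(1/|\alpha|)$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{t:1} and \ref{t:2}]
By Rouch\'e's theorem, $d_\pm$ has exactly one zero near each large zero of its leading part, at a distance bounded by a multiple of the error, and no other large zeros. Proposition \ref{p:pair} gives \eqref{eq:main}. Each of these points is the only element of its set in a disc centred on $\mathbb R$, so it is real by conjugation invariance.
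\end{proof}

\section{Stokes geometry of the Bistritzer--MacDonald potential}\label{s:geo}

In \S\S\ref{s:geo}--\ref{s:quant} we take $U=U_{\rm BM}$. With $\mu=2\pi/\sqrt3$, expanding the exponentials gives
\begin{equation}\label{eq:series}
q=\tfrac13\mu^2U_0(z,w)U_0(-z,-w)=2\mu^2\!\!\sum_{m-n\equiv2\bmod 6}\frac{(\mu z)^m(-\mu w)^n}{m!\,n!}.
\end{equation}
Factoring the term $l=0$ out of $U_0$ we also get
\begin{equation}\label{eq:factor}
\begin{gathered}
q=\tfrac13\mu^2(1-u(\eta)/\lambda)(1-\lambda v(\eta)),\qquad\lambda=e^{2\pi iz},\qquad\eta=\pi i(w-z)/\sqrt3,\\
u(\eta):=2\cos(\eta-\tfrac\pi3)e^{-\sqrt3\eta},\qquad v(\eta):=u(-\eta).
\end{gathered}
\end{equation}
With $E:=e^{\sqrt3\pi}>230$ we have
\begin{equation}\label{eq:uv}
u'=-4e^{-\sqrt3\eta}\sin\eta,\qquad uv=2\cos2\eta-1,\qquad u(\eta+\pi)=-u(\eta)/E.
\end{equation}
In particular $u,v\le1$ on $[-\pi,\pi]$.

\subsection{Progressive paths}

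Let $\mathcal R$ be the closed rhombus with vertices $0,\bar\tau,1,\tau$, and let $\mathcal R'=\mathcal R\setminus\{0,1\}$.

\begin{lemm}\label{l:prog}
For $z\in\mathcal R$ and $w\in[0,1]$ we have $q(z,w)\notin(-\infty,0]$, unless $z=w\in\{0,1\}$. Consequently $S(z)=\int_0^1\sqrt q\,dw$ is continuous on $\mathcal R$ and holomorphic near $\mathcal R'$, and $S(1-z)=S(z)=\overline{S(\bar z)}$.
\end{lemm}

\begin{proof}
By the argument principle and the open mapping theorem it suffices to consider $z\in\partial\mathcal R$. Since $q(1-z,1-w)=q(z,w)=\overline{q(\bar z,\bar w)}$, we can take $z=\tau r$, $0\le r\le1$.

Suppose that $rw\le\frac13$. By \eqref{eq:series}, $q=2\mu^2(\omega Q_0+Q_1+\bar\omega Q_2)$, where $Q_j$ is the sum of the terms $(\mu r)^m(\mu w)^n/m!n!$ with $n\equiv j\bmod3$. If $q\le0$ then $Q_0=Q_2\ge Q_1$. The term $(m,n)$ of $Q_2$ is the term $(m-1,n-1)$ of $Q_1$ multiplied by $\mu^2rw/mn\le\mu^2/15<1$. Hence $Q_2<Q_1$ if $w>0$. If $w=0<r$, then $Q_0>0=Q_2$.

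Suppose that $rw\ge\frac13$, so that $R:=\pi r/3$ and $W:=\pi w/3$ lie in $[\frac\pi9,\frac\pi3]$. Then every term of
\[
\bar\omega U_0(z,w)=e^{-\sqrt3R+i(R+2W-2\pi/3)}+e^{(\sqrt3+i)(R-W)}+e^{\sqrt3W+i(2\pi/3-2R-W)}
\]
has argument in $[-\frac\pi3,\frac\pi3]$. Moreover,
\[
\begin{split}
\Re\omega U_0(-z,-w)&=e^{\sqrt3R}\cos(R+2W-\tfrac{2\pi}3)-\tfrac12u(R-W)+e^{-\sqrt3W}\cos(2R+W)\\
&\ge\tfrac12(e^{\sqrt3R}-1)-e^{-\sqrt3W}>0,
\end{split}
\]
because $\frac12(e^{\sqrt3R}-1)e^{\sqrt3W}\ge\frac32eRW\ge e\pi^2/18>1$. So $q$ is a product of two numbers with positive real parts.
\end{proof}

\subsection{Monotonicity of a period}

The exponential decay needed in \S\ref{s:quant} will come from the next result.

\begin{prop}\label{p:mono}
The function $\vartheta(r):=\Im\big(S(\tau r)+S(\tau(1-r))\big)$ satisfies $\vartheta(0)=0$ and $\vartheta'>0$ on $(0,\frac12)$. For small $r>0$ we have $\vartheta'(r)\ge\delta r^{1/2}$.
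\end{prop}

\begin{proof}
Since $S(0)$ and $S(\tau)$ are real, $\vartheta(0)=0$. We will write $\vartheta$ as an integral between two turning points, continue it analytically in $\lambda$, and apply Cauchy's formula. Throughout, $\eta=x+iy$.

\smallskip\noindent1. We first invert $v$. On $\mathbb H$ put
\begin{equation}\label{eq:L}
L(\eta):=\log v=(\sqrt3-i)\eta-\tfrac{\pi i}3+\log(1+e^{2i(\eta+\pi/3)}).
\end{equation}
Since $L'=\sqrt3-\tan(\eta+\frac\pi3)$ has negative imaginary part, $L$ is injective. It sends $\mathbb R$ to the half-lines $n\pi(\sqrt3-i)+(-\infty,0]$, $n\in\mathbb Z$, and $\mathbb H$ onto their complement. Restricting to $-\pi<\Im L<0$ and reflecting, we see that the inverse $\ell$ of $v:(0,\pi)\to(-E,1)$ extends holomorphically to $\CC\setminus((-\infty,-E]\cup[1,\infty))$. It sends the lower sides of $[1,\infty)$ and $(-\infty,-E]$ to $\mathcal C$ and $\mathcal C+\pi$, where $\mathcal C:=L^{-1}([0,\infty))$ is a curve starting at $0$.

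Both $x$ and $y$ increase along $\mathcal C$. For $y$ this follows from $\Im L'<0$. For $x$, note that
\[
\partial_y\Im L=\Re L'=\sqrt3-\frac{\sin(2x+2\pi/3)}{\cos(2x+2\pi/3)+\cosh2y}.
\]
If this is $\le0$ at a point of $\mathcal C\cap\mathbb H$, then it is negative below that point. That gives $\Im L(x+i0)>0$, which is false for $x>-5\pi/6$.

On $\mathcal C$, \eqref{eq:L} gives $|\sqrt3y-x-\frac\pi3|\le\frac\pi2e^{-2y}$. For $x\ge\frac\pi2$ we obtain successively $y\ge0.6$, $y\ge1.2$ and
\begin{equation}\label{eq:C}
1.42\le y\le(x+1.14)/\sqrt3,\qquad v\ge2e^{\sqrt3x}\sinh y\ge3.8\,e^{\sqrt3x}>57.
\end{equation}

\smallskip\noindent2. For $\lambda\notin(-\infty,-E]\cup[-1/E,\infty)$ we define
\[
\Pi(\lambda):=\int_{-\ell(\lambda)}^{\ell(1/\lambda)}\sqrt{(1-u/\lambda)(1-\lambda v)}\,d\eta .
\]
The path consists of $-\ell(s\lambda)$, $1\ge s\ge0$, then $[-\frac\pi6,\frac\pi6]$, then $\ell(s/\lambda)$, $0\le s\le1$. The radicand has no zeros inside the path. For real $\lambda$, and on the middle piece, this is clear. On the last piece
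\begin{equation}\label{eq:last}
1-\lambda v=1-s,\qquad 1-u/\lambda=1-(2\cos2\eta-1)/s,
\end{equation}
and a zero of the second factor forces $\eta$, and hence $\lambda$, to be real. The first piece is symmetric. We take the root which is positive for real $\lambda$. Then $\Pi$ is holomorphic and $\Pi(1/\lambda)=\Pi(\lambda)=\overline{\Pi(\bar\lambda)}$. By \eqref{eq:L}, $u$ is bounded where $-\pi\le\Im L\le0$, and the length of the path is $\OO(\log|2/\lambda|)$ for $|\lambda|\le1$. Hence
\begin{equation}\label{eq:growth}
\Pi(\lambda)=\OO(|\lambda|^{-1/2}\log|2/\lambda|),\qquad|\lambda|\le1 .
\end{equation}

We claim that
\begin{equation}\label{eq:thPi}
\vartheta(r)=\tfrac2{\sqrt3}\,\Pi(e^{2\pi ir}),\qquad0<r<1.
\end{equation}
By Lemma \ref{l:prog} and $\mathbb G$-invariance, $\arg(q(r,w)dw^2)\in(-\pi,\pi)$ on the sides of the two lattice triangles forming $\mathcal R$. Going counterclockwise around one of them, this argument jumps by $-2\pi/3$ or by $4\pi/3$ at each corner. So the triangle contains at most one zero of $q(r,\cdot)$, and if it contains one then all the jumps are $-2\pi/3$. In that case, at each corner one value of $\sqrt q$ satisfies $\Re(\sqrt q\,dw)>0$ along both sides directed away from the corner.

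For $r$ near $\frac12$ each triangle does contain a zero, namely an endpoint of the path defining $\Pi$, because $\frac\pi6<\ell(-1)<\frac\pi4$. Integrating along $1\to\bar\tau\to0\to\tau\to1$, with $\sqrt q<0$ at $w=1$, we get
\[
\oint\sqrt{q(r,w)}\,dw=S(\tau(1-r))-S(\bar\tau r)+S(\tau r)-S(\bar\tau(1-r))=2i\vartheta(r).
\]
Collapsing the contour onto the path joining the two zeros gives \eqref{eq:thPi} near $\frac12$. Both sides are real analytic, so it holds on $(0,1)$.

\smallskip\noindent3. We now compute the boundary values of $\Pi$. For $0<\lambda<1$ let $\eta_0=-\ell(\lambda)\in(-\frac\pi6,0)$, and let $\eta_1=x_1+iy_1\in\mathcal C$ satisfy $v(\eta_1)=1/\lambda$. Put
\[
I(\lambda):=\Re\int_{\eta_0}^{\eta_1}\sqrt{(u-\lambda)(1/\lambda-v)}\,d\eta ,
\]
where we integrate along $[\eta_0,0]$ and then along $\mathcal C$, and the root is positive at $0$. Then
\begin{equation}\label{eq:disc}
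\Im\Pi(\lambda+i0)=I(\lambda),\qquad\Im\Pi(-\lambda/E+i0)=-I(\lambda).
\end{equation}
Indeed, for a parameter $\lambda'\in\mathbb H$ we have $\Im(1-u/\lambda')\ge0$ on the first two pieces of the path. On the last piece, by \eqref{eq:last}, this imaginary part has the sign of $\sin2x$, and $1-u/\lambda'>0$ at $x=\frac\pi2$. So the root of this factor is the principal one as long as $x<\pi$. As $\lambda'\to\lambda$, the real segments traversed twice cancel, and the integrand is in $i\mathbb R_+$ on $(\eta_0,0)$. This is the first formula. As $\lambda'\to-\lambda/E$, the integrand is real up to $\eta_0+\pi$ and is in $-i\mathbb R_+$ on $(\eta_0+\pi,\pi)$, after which the path follows $\mathcal C+\pi$. A shift by $\pi$ and \eqref{eq:uv} give the second formula.

\smallskip\noindent4. We show that $I>0$. Suppose first that $x_1\le\frac\pi2$, which by \eqref{eq:C} includes all $\lambda\ge1/57$. On $\mathcal C$ we then have $\Im u\le0$ by \eqref{eq:uv}. The integrand has argument in $[-\frac\pi2,0]$, while $\arg d\eta\in[0,\frac\pi2]$. Hence $I$ is at least the integral over $[\eta_0,0]$. Since $u(-\frac\pi{12})>0.81$ and $u=1-2\eta^2+\OO(\eta^3)$, this gives
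\begin{equation}\label{eq:Ilow}
I\ge0.14\ \text{ on }[\tfrac14,\tfrac12],\qquad I(\lambda)\ge\delta(1-\lambda)^{3/2}\ \text{ on }[\tfrac12,1).
\end{equation}
Also $y_1\le1.57$, so the path has length less than $3.7$ and $|u|\le2\cosh1.57<5.1$ on it. Therefore
\begin{equation}\label{eq:Iup}
I\le10\ \text{ on }[0.96,1).
\end{equation}

Now suppose that $x_1>\frac\pi2$, so that $\lambda\le e^{-\sqrt3x_1}/3.8<0.018$. We deform the path to $[\eta_0,x_1]+i0$ followed by $[x_1,\eta_1]$. In the region swept out $|v|<1/\lambda$ except at $\eta_1$, since $|v|$ increases with $y$ and along $\mathcal C$. If $u=\lambda$ there, then $|\cos(x-\frac\pi3)|$ and $y$ are less than $0.14$. For such $y>0$ the equation $\Im u=0$ reads $|\cot(x-\frac\pi3)|=\tanh y\cot\sqrt3y>\frac12$, a contradiction. So no zero is crossed.

We estimate $\lambda^{1/2}I$, whose integrand is $\sqrt{(u-\lambda)(1-\lambda v)}$. On the real axis it is positive or imaginary up to $11\pi/6$. The values of $u$ at $-\frac\pi{12},\frac\pi6,\frac\pi3,\frac\pi2$ exceed $0.81,\,0.69,\,0.32,\,0.11$, and a lower Riemann sum shows that $[-\frac\pi{12},\frac\pi2]$ contributes more than $1.09$. Everywhere on the path the squared modulus of the integrand is at most $4.54\,e^{-\sqrt3x}\cosh y$. So the real segment beyond $11\pi/6$, if present, contributes less than $0.02$ in modulus. By the Cauchy--Schwarz inequality the vertical segment contributes at most
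\[
(4.54\,e^{-\sqrt3x_1}y_1\sinh y_1)^{1/2}<1.05 .
\]
Here we replaced $y_1$ by its upper bound in \eqref{eq:C}, which gives a decreasing function of $x_1\geq\frac\pi2$. Thus $I>0$ in this case too.

\smallskip\noindent5. Consider $\Pi$ as a function of $s=-\frac12(\lambda+1/\lambda)$. By \eqref{eq:growth}, \eqref{eq:disc} and Cauchy's formula, for $-1<s\le1$,
\[
\pi\frac{d\Pi}{ds}=\int_0^1I(\lambda)\big(\kappa_s(\lambda)-E^{-1}\kappa_s(-\lambda/E)\big)\,d\lambda,\qquad\kappa_s(\lambda):=\frac{2(1-\lambda^2)}{(1+2s\lambda+\lambda^2)^2}.
\]
We have $\kappa_s(\lambda)\ge\frac14(1-\lambda)$ and $E^{-1}\kappa_s(-\lambda/E)<0.01$. So the integrand is nonnegative for $\lambda\le0.96$. By \eqref{eq:Ilow} and \eqref{eq:Iup}, the interval $[\frac14,\frac12]$ contributes at least $0.004$, and $[0.96,1]$ at least $-0.002$. Hence $d\Pi/ds>0$. Since $s=-\cos2\pi r$ in \eqref{eq:thPi}, we get $\vartheta'>0$ on $(0,\frac12)$. For small $r$ the interval $r\le1-\lambda\le2r$ contributes at least $\delta r^{-1/2}$, and the last claim follows.
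\end{proof}

\section{WKB approximation}\label{s:wkb}

\subsection{Solutions attached to lattice points}

Let $\phi_0$ be the solution of \eqref{eq:ode} with
\[
\phi_0(z,0)=(1,0)^t\quad\text{(scalar)},\qquad\phi_0(z,0)=z^{-1}(1,i)^t\quad\text{(chiral)}.
\]
Then $\mathscr C\phi_0=\phi_0$, so the solutions $\phi_c:=\mathscr L_c\phi_0$ satisfy $g\phi_c=\phi_{gc}$ for $g\in\mathbb G$. We put $F_{cc'}:=\Wr(\phi_c,\phi_{c'})$, and we set $\nu=\frac12$ in the scalar model and $\nu=-1$ in the chiral model.

\begin{lemm}\label{l:wkb}
There is a function $B(z)=z^\nu B_0(z)$, with $B_0$ holomorphic and nonzero near $\{|z|\le1\}$ and $B_0(\tau z)=B_0(z)$, such that
\begin{equation}\label{eq:F}
F_{01}(z)=B(z)B(1-z)e^{\Sigma(z)},\qquad\Sigma(z)=\Sigma(1-z)=\alpha S(z)+\OO(1/|\alpha|),
\end{equation}
in a neighbourhood of any compact subset of $\mathcal R'$. For $z\in\mathcal R$ near $0$ with $|\alpha||z|^{3/2}\ge C$, the same holds with the error $\OO(1)$.
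\end{lemm}

\begin{proof}
Let $\rho^2=a/\sqrt q$ and $e_\pm=(\rho,\pm1/\rho)^t$, and write $\phi_1=y_+e_++y_-e_-$. With $\beta=\partial_w\log\rho$ and $m=y_+/y_-$, equation \eqref{eq:ode} becomes
\[
\partial_wm=2\alpha\sqrt q\,m-\beta(1-m^2),\qquad\partial_w\log y_-=-\alpha\sqrt q-\beta m .
\]

We first examine the initial data. We have $U_0(z,0)=2\pi izp(z)$, where $p(z)=\sum_j(2\pi iz/3)^{3j}/(3j+1)!$ satisfies $|p-1|<\frac12$ for $|z|\le1$. The coefficient of $e_+$ in $\phi_0(z,0)$ is therefore a nonzero constant times
\[
\begin{aligned}
B(z)&=z^{1/2}(p(z)p(-z))^{1/4}&&\text{(scalar)},\\
B(z)&=z^{-1}\big((p(z)/p(-z))^{1/4}+(p(-z)/p(z))^{1/4}\big)&&\text{(chiral)}.
\end{aligned}
\]
These functions have the stated form. The half-turn $z\mapsto1-z$ exchanges $\phi_0$ with $\phi_1$, and $e_+$ with a constant multiple of $e_-$. So $y_-(z,1)$ is a nonzero constant times $B(1-z)$, and $m(z,1)$ is bounded.

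Put $d=w+|z|^{1/2}$. For the $z$'s under consideration and $0\le w\le1$,
\[
\Re(\alpha\sqrt q)\ge\delta|\alpha|d^2,\qquad|\beta|\le C/d .
\]
Away from $d=0$ this is Lemma \ref{l:prog}. Near $d=0$ it follows from $|\arg z|\le\frac\pi3$ and the Taylor expansions
\begin{equation}\label{eq:taylor}
q=\mu^4z^2+\tfrac1{12}\mu^6w^4+\OO(d^7),\qquad-\tfrac i2U=-i\mu^2z+\tfrac1{\sqrt{12}}\mu^3w^2+\OO(d^5).
\end{equation}
Thus $\partial_w|m|\ge2\delta|\alpha|d^2|m|-C/d$ as long as $m$ stays bounded. We integrate backwards from $w=1$. With $\epsilon=1/(|\alpha|d^3)$, which increases as $w$ decreases, comparison gives $|m|\le C(e^{-\delta|\alpha|(1-w)}+\epsilon)$ as long as $\epsilon$ is small. In that range,
\begin{equation}\label{eq:phi1}
\phi_1(z,w)=y_-(z,1)\exp\Big(\alpha\int_w^1\sqrt{q(z,w')}\,dw'+\OO(\epsilon)\Big)\big(e_-+\OO(\epsilon)e_+\big).
\end{equation}
Taking the Wronskian with $\phi_0$ at $w=0$, and absorbing a constant into $B$, gives \eqref{eq:F}. The symmetry of $\Sigma$ follows from \eqref{eq:cov}.
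\end{proof}

\subsection{The model at the centre}

Four turning points merge at $z=0$. We put $w=h_1y$ and $z=h_2\zeta$, where $h_j$ is a positive constant times $|\alpha|^{-j/3}$, chosen so that $|\alpha|^2h_1^2q\to y^4+\zeta^2$. In the scalar model we also multiply solutions by $(|\alpha|h_1)^{-\sigma_3/2}$, which preserves Wronskians. By \eqref{eq:taylor}, equation \eqref{eq:ode} converges to
\[
\partial_y\varphi=\begin{pmatrix}0&1\\y^4+\zeta^2&0\end{pmatrix}\varphi\quad\text{(scalar)},\qquad\partial_y\varphi=(y^2\sigma_1+\zeta\sigma_2)\varphi\quad\text{(chiral)}.
\]
By the classical theory of irregular singular points \cite{Si,Wa}, for $j\in\mathbb Z/6\mathbb Z$ there is a unique solution with
\[
\varphi_j=e^{-(-1)^jy^3/3}\rho_0^{\sigma_3}\big((1,-(-1)^j)^t+\OO(1/y)\big),\qquad y\to\infty,\quad|\arg y-\tfrac{j\pi}3|<\tfrac\pi2,
\]
where $\rho_0=1/y$ (scalar) or $\rho_0=1$ (chiral). Thus $\Wr(\varphi_j,\varphi_{j+1})=2(-1)^j$ and $\varphi_{j+1}-\varphi_{j-1}=s_j(\zeta)\varphi_j$.

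\begin{lemm}\label{l:stokes}
For real $\zeta$ we have $|s_0(\zeta)|\le\sqrt3$.
\end{lemm}

\begin{proof}
We use the relation between Stokes multipliers which, for the quartic oscillator, goes back to \cite{Si,Vo}. The symmetry $\varphi(y)\mapsto\sigma_3\varphi(-y)$ gives $s_{j+3}=s_j$. Computing $\Wr(\varphi_2,\varphi_4)=2s_3$ from $\varphi_2=\varphi_0+s_1\varphi_1$ and $\varphi_4=\varphi_0-s_{-1}\varphi_{-1}$, we find
\[
s_0(1+s_1s_{-1})=-(s_1+s_{-1}).
\]
In the chiral model $\sigma_1\overline{\varphi_j(\bar y)}=-(-1)^j\varphi_{-j}(y)$. Hence $s_{-1}=\bar s_1$ and $|s_0|\le1$.

In the scalar model $\overline{\varphi_j(\bar y)}=\varphi_{-j}(y)$, so $s_{-1}=-\bar s_1$. If $u_\zeta$ is the first component of $\varphi_0$, then
\[
|s_1|^2-1=-\tfrac12\Wr(\varphi_0,\varphi_3)=-u_\zeta(0)u_\zeta'(0)=:Z(\zeta).
\]
The functions $u_\zeta$ are positive and decreasing, and $u_0u_\zeta'-u_0'u_\zeta=-\zeta^2\int_y^\infty u_0u_\zeta\le0$. So $u_\zeta/u_0$ decreases to $1$, and $Z(\zeta)\ge Z(0)$. From $u_0=(2y/3\pi)^{1/2}K_{1/6}(y^3/3)$ we get $Z(0)=2$. Therefore $|s_0|\le2\sqrt{Z+1}/Z\le\sqrt3$.
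\end{proof}

Let $N_0(z):=y_-(0,1)e^{\alpha(S(0)+S_1z)}$, where $S_1=\int_0^1\partial_z\sqrt q(0,w)\,dw$. In the rescaled variables,
\begin{equation}\label{eq:limit}
\phi_1/N_0\longrightarrow\varphi_0\quad\text{uniformly for bounded $y$ and $\zeta$ with $|\arg\zeta|\le\tfrac\pi3$.}
\end{equation}
To see this, note that $\partial_z\sqrt q(0,w)=\OO(w^3)$. For $w^2\ge C|z|$, $\sqrt q$ differs from its linearisation in $z$ by $\OO(|z|^2/w^2)$. So for large fixed $y>0$ the exponent in \eqref{eq:phi1} equals $\alpha(S(0)+S_1z)-y^3/3+\OO(1/y)+o(1)$. It follows that $\phi_1/N_0$ is locally bounded, and that each subsequential limit solves the model equation with the asymptotics of $\varphi_0$.

\section{Quantisation condition}\label{s:quant}

We now prove Proposition \ref{p:main} for $U_{\rm BM}$.

\subsection{Frames on a fundamental domain}

The triangle $\Delta$ with vertices $0,\bar z_S,z_S$ is a fundamental domain of $\mathbb G$. We label its sides by $c\in\{0,\tau,\bar\tau\}$:
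\[
\partial_0\Delta=[\bar z_S,z_S],\qquad\partial_\tau\Delta=[0,z_S],\qquad\partial_{\bar\tau}\Delta=[0,\bar z_S].
\]
Across $\partial_c\Delta$ lies $g_c\Delta$, where $g_0z=1-z$, $g_\tau z=\tau z$ and $g_{\bar\tau}z=\bar\tau z$. In each case $g_c1=c$.

We use $x=\wp'(z)/\wp'(z_S)$ as a second coordinate. It maps the interior of $\Delta$ conformally onto $\mathbb H$, the vertices $0,\bar z_S,z_S$ to $\infty,-1,1$, and the median $(0,\frac12]$ to $i[0,\infty)$. It satisfies $x(g_c^{-1}z)=-x(z)$.

For $z\in\Delta\setminus\{0\}$ with $\Im z\ge0$, \eqref{eq:cov} and \eqref{eq:F} give
\begin{equation}\label{eq:FF}
\begin{aligned}
F_{0\tau}(z)&=\tau F_{01}(\bar\tau z)=\tau^{1-\nu}B(z)B(1-\bar\tau z)e^{\Sigma(\bar\tau z)},\\
F_{1\tau}(z)&=\omega F_{01}(\tau(1-z))=\omega B(1-z)B(1-\bar\tau z)e^{\Sigma(\tau(1-z))},
\end{aligned}
\end{equation}
where $\tau^\nu=e^{\pi i\nu/3}$. The second formula is uniform up to $z=0$. For $\Im z\le0$ we replace $\tau,\omega$ by $\bar\tau,\bar\omega$.

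For $\Phi\in\{S,\Sigma\}$, let $\Phi^\flat$ be equal to $\Phi(z)$ on $\partial_0\Delta$ and to $\Phi(c(1-z))$ on the other sides $\partial_c\Delta$. This involves only the values of $\Phi$ on $[\bar\tau,\tau]\subset\mathcal R'$. Since $\Phi(1-z)=\Phi(z)$, it is an even H\"older continuous function of $x\in\mathbb R\cup\{\infty\}$. By the Plemelj--Privalov theorem,
\[
G_\Phi(x):=\frac x{\pi i}\int_0^\infty\frac{\Phi^\flat(y)}{y^2-x^2}\,dy,\qquad x\in\mathbb H,
\]
extends continuously to $\Delta$, and
\begin{equation}\label{eq:G}
G_\Phi(x)+G_\Phi(-x)=\Phi^\flat(x),\quad x\in\mathbb R,\qquad G_\Sigma=\alpha G_S+\OO(1/|\alpha|).
\end{equation}
As $S^\flat$ is real, $G_S(-\bar x)=\overline{G_S(x)}$. Near infinity $S^\flat$ is a smooth function of $|x|^{-1/3}$. Subtracting a suitable multiple of $(x+i)^{-1/3}$ from $G_S$, and applying the same theorem with exponent $\frac23$ in the variable $1/x$, shows that
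\begin{equation}\label{eq:affine}
\text{$G_S$ is an affine function of $z$ up to $\OO(|z|^2)$.}
\end{equation}

We put $N(z):=\sqrt{\wp(z)}\,e^{-G_\Sigma}/B(1-z)$, with the root positive on the median. By \eqref{eq:F}, \eqref{eq:FF}, \eqref{eq:G} and $\tau\omega=-1$,
\begin{equation}\label{eq:szego}
N(z)N(g_c^{-1}z)F_{1c}(z)=-\wp(z),\qquad z\in\partial_c\Delta .
\end{equation}
Our frames are $(\hat\phi,\chi_c)$, where
\[
\hat\phi:=N\phi_1,\qquad\chi_c:=-\frac{\wp\,\phi_c}{NF_{1c}},\qquad\Wr(\hat\phi,\chi_c)=-\wp .
\]
Identity \eqref{eq:szego} says that $\chi_c=g_c\hat\phi$ on $\partial_c\Delta$. The frames are related by
\begin{equation}\label{eq:t}
\chi_c-\chi_{c'}=t_{cc'}\hat\phi,\qquad t_{cc'}=-\frac{\wp\,F_{cc'}}{N^2F_{1c}F_{1c'}} .
\end{equation}

Let $\Gamma=\Gamma_+\cup\Gamma_-\cup\Gamma_\infty$ in the $x$-plane, where $\Gamma_\pm$ is the polygonal line through $\pm1$, $\pm1+i$ and $2i$, and $\Gamma_\infty=i[2,\infty)$. It cuts $\Delta$ into three pieces $\Delta_c$, adjacent to $\partial_c\Delta$. For large $\alpha$, $F_{1c}\ne0$ on the closure of $\Delta_c$, so the frame $(\hat\phi,\chi_c)$ can be used there.

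\subsection{Estimates of the transition coefficients}

In the first and second quadrants of the $x$-plane, respectively, \eqref{eq:FF} gives
\begin{equation}\label{eq:tH}
\begin{gathered}
t_{0\tau}=\tau^{-1-\nu}e^{-2H_+},\qquad t_{0\bar\tau}=\tau^{1+\nu}e^{-2H_-},\\
2H_\pm:=\Sigma(z)+\Sigma(\tau^{\pm1}(1-z))-\Sigma(\tau^{\mp1}z)-2G_\Sigma .
\end{gathered}
\end{equation}
By \eqref{eq:G} and $\Sigma(1-z)=\Sigma(z)$, we have $H_+(x)=-H_-(-x)$ for $x>0$. So $H_+(x)$ and $-H_-(-x)$ form a single holomorphic function $H$ on any fixed bounded part of $\{\Re x>0\}$. It satisfies $H=\alpha h+\OO(1/|\alpha|)$, where $h$ is defined in the same way with $S$ in place of $\Sigma$.

The function $h$ is holomorphic and bounded in the right half-plane, and $h(\bar x)=-\overline{h(x)}$. At the point $x=x(r)=iy$ of the median we have $2\Im h=\vartheta(r)$. The Schwarz formula and an integration by parts give
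\begin{equation}\label{eq:h}
h(x)=\frac i\pi\int_0^\infty\frac{x\,\vartheta}{x^2+y^2}\,dy=\frac1{2\pi}\int_0^{1/2}\log\frac{x+x(r)}{x-x(r)}\,\vartheta'(r)\,dr .
\end{equation}
From $\wp'^2=4\wp^3-|\wp'(z_S)|^2$ we get $|dy|/(1+y^2)=3|\wp'(z_S)|\,dr/(2\wp(r))$. Comparing with \eqref{eq:gamma} we see that $2h(1)=\pi i/\gamma$. In particular $0<\gamma<\infty$, by Proposition \ref{p:mono}, and
\begin{equation}\label{eq:tstar}
t_*:=t_{0\tau}|_{x=1}=\tau^{-1-\nu}e^{-\pi i\alpha/\gamma}+\OO(1/|\alpha|).
\end{equation}

We orient the three arcs of $\Gamma$ and put $t=t_{cc'}$ on the arc which has $\Delta_{c'}$ on its left and $\Delta_c$ on its right.

\begin{lemm}\label{l:jump}
Uniformly in $x$,
\[
\begin{aligned}
|t(x)|&\le(1+o(1))|t_*|^{\pm1}e^{-\delta|\alpha||x\mp1|},&&x\in\Gamma_\pm,\\
|t(x)|&\le\min\big(\sqrt3+o(1),\ Ce^{-\delta|\alpha||x|^{-1/2}}\big),&&x\in\Gamma_\infty .
\end{aligned}
\]
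\end{lemm}

\begin{proof}
Proposition \ref{p:mono} and \eqref{eq:h} show that $\Re h>0$ for $\Im x>0$, $\Re x\ge0$, that $ih'(1)>0$, and that $\Re h\ge\delta z^{3/2}$ on $\Gamma_\infty$. For the last bound, restrict the integral to $z/2\le r\le z$. Since $\Im\alpha$ is bounded, the estimates on $\Gamma_\pm$ follow from \eqref{eq:tH}.

On $\Gamma_\infty$ we have $t_{\tau\bar\tau}=t_{0\bar\tau}-t_{0\tau}$, and $z^{3/2}$ is comparable to $|x|^{-1/2}$. The last statement of Lemma \ref{l:wkb} gives the exponential bound when $|\alpha|z^{3/2}\ge C$. It remains to prove that $|t|\le\sqrt3+o(1)$ when $\zeta=z/h_2$ is bounded.

For $|\arg\zeta|\le\frac\pi6$ put $\Xi(\zeta):=|\wp/(2N^2N_0^2)|$. We have $\phi_{\tau^{\pm1}}=\mathscr C^{\pm1}\phi_1$, and $\mathscr C^{\pm1}\varphi_0$ is a unimodular multiple of $\varphi_{\mp1}$. Hence \eqref{eq:limit} and \eqref{eq:t} give
\[
|t|=\Xi(\zeta)\,(|s_0(\zeta)|+o(1)),\qquad\zeta>0,
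\]
while \eqref{eq:limit} and \eqref{eq:szego} give $\Xi(\zeta)\Xi(\bar\tau\zeta)\to1$ for $\arg\zeta=\frac\pi6$. By \eqref{eq:affine} and $|\alpha|h_2^2\to0$, we have $\log\Xi=A_\alpha+\Re(A'_\alpha\zeta)+o(1)$ for some constants $A_\alpha\in\mathbb R$, $A'_\alpha\in\CC$. So $2A_\alpha+\sqrt3|\zeta|\Re A'_\alpha\to0$ for every $|\zeta|>0$. Thus $A_\alpha$ and $\Re A'_\alpha$ tend to $0$, and $\Xi\to1$ uniformly for bounded $\zeta>0$. Lemma \ref{l:stokes} concludes the proof.
\end{proof}

\subsection{Construction of the adapted pair}

For $\varepsilon=\pm1$ we look for $\psi_\varepsilon$ in the form
\[
\psi_\varepsilon=f_1\hat\phi+f_2\chi_c\quad\text{on }\Delta_c,\qquad f_1(x)=\varepsilon f_2(-x),
\]
where
\begin{equation}\label{eq:int}
f_2=1+\varepsilon\mathcal Kf_2,\qquad\mathcal Kf(x):=-\frac1{2\pi i}\int_\Gamma\frac{x\,t(y)f(y)}{y(x+y)}\,dy .
\end{equation}
We solve \eqref{eq:int} on $\Gamma$ in the norm $\|f\|=\sup_\Gamma|f|/\varrho$, where
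\[
\varrho:=|t_*|^{\mp1/2}|x\mp1|^{-2/5}\ \text{ on }\Gamma_\pm,\qquad\varrho:=|x|^{2/5}\ \text{ on }\Gamma_\infty .
\]
The kernel $x/(y(x+y))=1/y-1/(x+y)$ is $\OO(|y|^{-2})$, except when $x,y\in\Gamma_\infty$ and when $x,y$ lie on opposite vertical segments of $\Gamma_\pm$. By Lemma \ref{l:jump}, $\int_\Gamma|t|\varrho|y|^{-2}|dy|\to0$. In the two exceptional cases we use, respectively,
\[
\frac1{2\pi}\int_0^\infty\frac{s\,r^{2/5}\,dr}{r(s+r)}=\frac{s^{2/5}}{2\sin\frac{2\pi}5},\qquad\frac1{2\pi}\int_0^\infty\frac{r^{-2/5}\,dr}{s+r}=\frac{s^{-2/5}}{2\sin\frac{2\pi}5}.
\]
The result is
\[
\|\mathcal K\|\le\frac{\sqrt3}{2\sin\frac{2\pi}5}+o(1)<0.92 .
\]
Lemma \ref{l:jump} and $s+r\ge s^\theta r^{1-\theta}$, $\theta\in\{\frac25,\frac35\}$, also give $\|\mathcal K1\|=\OO(|\alpha|^{-2/5})$. So the Neumann series converges, depends holomorphically on $\alpha$, and $|f_2-1|\le C|\alpha|^{-2/5}\varrho$ on $\Gamma$. Consequently
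\begin{equation}\label{eq:L1}
\int_\Gamma|tf_2|\,|y|^{-2}\,|dy|=\OO(1/|\alpha|).
\end{equation}

Formula \eqref{eq:int} extends $f_2$ holomorphically to $\CC\setminus(-\Gamma)$, and $f_1$ has the jump $tf_2$ across $\Gamma$. By \eqref{eq:t}, $\psi_\varepsilon$ has no jump. At the corners and at the junction of $\Gamma$ its singularities are at most logarithmic, and hence removable. Since $\chi_c=g_c\hat\phi$ on each side and $f_1(x)=\varepsilon f_2(-x)$, we have $g_c\psi_\varepsilon=\varepsilon\psi_\varepsilon$ on $\partial_c\Delta$. By Morera's theorem, $\psi_\varepsilon$ extends to the plane with the images of the vertices removed, with $\mathscr L_c\psi_\varepsilon=\psi_\varepsilon$ for $c\in\Lambda$ and $\mathscr C\psi_\varepsilon=\varepsilon\psi_\varepsilon$.

For fixed $\alpha$ we have
\begin{equation}\label{eq:ends}
f_j=\OO(|x\mp1|^{-2/5}),\quad x\to\pm1,\qquad f_j=\OO(|x|^{2/5}),\quad x\to\infty .
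\end{equation}
Outside small sectors around the contour this follows from \eqref{eq:int}. Inside them we first rotate the end of the contour, which is possible since $t$ is holomorphic and bounded in a sector around each end. Near the vertices $\hat\phi$ and $\chi_c$ are $\OO(|\wp|^{1/2})$. Hence $\psi_\varepsilon=\OO(|z|^{-11/5})$ near $0$ and $\psi_\varepsilon=\OO(|z-z_S|^{-7/10})$ near $z_S$. So the pole at $0$ has order at most two, and the singularity at $z_S$ is removable. At $x=0$ we have $(f_1,f_2)=(\varepsilon,1)$, so $\Wr(\psi_+,\psi_-)=-2\wp(\frac12)\ne0$ there. Thus $\psi_\pm$ is an adapted pair.

\subsection{Vanishing at the corner}

In a small fixed disc around $x=1$ put
\[
\xi:=H(x)-H(1)=\alpha h'(1)(x-1)\big(1+\OO(|x-1|)+o(1)\big).
\]
Then $\xi$ is nearly positive on $\Gamma$ and nearly negative on $-\Gamma$. By \eqref{eq:tH}, when we cross from $\Re x<1$ to $\Re x>1$, $f_1$ jumps by $t_*e^{-2\xi}f_2$ on $\Gamma$, and $f_2$ jumps by $t_*^{-1}e^{2\xi}f_1$ on $-\Gamma$.

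Let $k_\theta(\xi):=(2\xi/\pi)^{1/2}e^\xi K_\theta(\xi)$, $\theta\in\{\frac13,\frac23\}$, where $K_\theta$ is the modified Bessel function. We use the following facts \cite[Chapter 10]{DLMF}. The function $\xi^{\theta-1/2}k_\theta$ has a nonzero limit at $0$, we have $k_\theta=1+\OO(1/\xi)$ as $\xi\to\infty$ with $|\arg\xi|\le\frac54\pi$, and
\[
k_\theta(\xi e^{\pi i})-k_\theta(\xi e^{-\pi i})=2i\cos(\pi\theta)e^{-2\xi}k_\theta(\xi).
\]
It follows that the columns of
\[
Y:=\begin{pmatrix}k_{1/3}(-\xi)&k_{2/3}(-\xi)\\ it_*^{-1}k_{1/3}(\xi)&-it_*^{-1}k_{2/3}(\xi)\end{pmatrix},
\]
with the principal branches continued up to $\pm\Gamma$, have the same jumps as $(f_1,f_2)^t$. Liouville's theorem in $\xi$ gives $\det Y=-2i/t_*$. Thus $(p_1,p_2)^t:=Y^{-1}(f_1,f_2)^t$ has no jumps. By \eqref{eq:ends} it is $\OO(|x-1|^{-17/30})$, so it is holomorphic in the disc.

Near $z_S$ the size of $\psi_\varepsilon$ is comparable to $|x-1|^{1/6}(|f_1|+|f_2|)$. The two columns of $Y$ have sizes $|x-1|^{1/6}$ and $|x-1|^{-1/6}$. So $\psi_\varepsilon$ vanishes at $z_S$ if and only if $d_\varepsilon(\alpha):=2p_2(1)=0$.

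On the boundary of the disc, \eqref{eq:L1} gives $(f_1,f_2)=(\varepsilon,1)+\OO(1/|\alpha|)$. (Near the two points of $\pm\Gamma$ we deform the contour slightly; $t$ is exponentially small there.) Also $|\xi|\ge\delta|\alpha|$ on that circle, so $2p_2=f_1+it_*f_2+\OO(1/|\alpha|)$. By the mean value property, $d_\varepsilon$ is holomorphic in $\alpha$ and
\[
d_\varepsilon=\varepsilon+it_*+\OO(1/|\alpha|).
\]
Since $i\tau^{-1-\nu}=\varkappa$, formula \eqref{eq:tstar} completes the proof of Proposition \ref{p:main} for $U_{\rm BM}$.\qed

\section{The potential with a real phase}\label{s:real}

We now prove Proposition \ref{p:main} for $U=i\overline{U_{\rm BM}}^{\,2}$, working on $w=\bar z$. As observed in \cite{DZZ}, $q=-f^2$, where
\[
f=\partial_{\bar z}\varphi,\qquad\varphi=\frac{8\pi}{3\sqrt3}\sum_{l=0}^2\sin\theta_l,\qquad\theta_l=\langle z,4\pi i\omega^l/\sqrt3\rangle .
\]
Here $\varphi$ is real, $\varphi(\tau z)=-\varphi(z)$ and $\varphi(z_S)=4\pi$. The function $f$ vanishes when the three numbers $\cos\theta_l$ agree. As $\sum\theta_l=0$, that happens only at $0$ and $\pm z_S$ modulo $\Lambda$.

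\subsection{Reduction to an oscillatory system}

We have $2if=\overline{U_{\rm BM}(z)U_{\rm BM}(-z)}$. To leading order, $\overline{U_{\rm BM}}$ is a nonzero multiple of $\bar z$ at $0$ and of $z+z_S$ at $-z_S$, and it does not vanish at $z_S$. So $\wp a/f$ has even winding number around each of the three points, and it has a single valued square root $\rho$. This root has a nonzero limit at $z_S$, and $\rho$ and $\wp/\rho$ are bounded near $\pm z_S$. Near $0$ it is asymptotic to a multiple of $|z|^{-2}$ (scalar) or of $z^{-1}$ (chiral).

The substitution $\psi=\diag(\rho,\wp/\rho)\,y$ turns the equation into
\[
\mathscr Qy:=\partial_{\bar z}y-(\alpha fJ+m\sigma_3)y=0,\qquad J:=i\sigma_2,\qquad m:=\tfrac12\partial_{\bar z}\log(f/a).
\]
The function $m$ is bounded, except that $m=1/\bar z+\OO(|z|)$ near $0$ in the scalar model. The rotation $\mathscr C$ acts by $y\mapsto\sigma y(\bar\tau z)$, with $\sigma=\sigma_3$ (scalar) or $\sigma=\sigma_1$ (chiral). The operator $\mathscr L_c$ acts by $y\mapsto\pm y(z-c)$. The sign is a rotation invariant character of $\Lambda$, so it is trivial.

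\begin{lemm}\label{l:par}
There is an invertible matrix function $Y_0$ on $\CC\setminus\Lambda$, holomorphic in $\alpha$ and invariant under $\Lambda$ and $z\mapsto\omega z$, with the following properties. Locally uniformly, $Y_0=e^{\alpha\varphi J}+o(1)$. For fixed $\alpha$, $\diag(\rho,\wp/\rho)Y_0=\OO(|z|^{-2})$ near $0$. Finally, $R:=Y_0^{-1}\mathscr QY_0$ is uniformly bounded and tends to $0$ weakly.
\end{lemm}

\begin{proof}
In the chiral model we take $Y_0=e^{\alpha\varphi J}$. In the scalar model we modify it near $0$ using Bessel functions of order $\frac16$, as suggested by the ansatz in \cite{DZZ}. The matrix
\[
X(s):=\sqrt{\frac{\pi s}2}\begin{pmatrix}J_{-1/6}(s)&J_{1/6}(s)\\-J_{5/6}(s)&J_{-5/6}(s)\end{pmatrix}=X_0(s)s^{\sigma_3/3}
\]
solves $X'=(J+\frac1{3s}\sigma_3)X$. Here $X_0$ is entire and invertible, and $X_0(-s)=\sigma_3X_0(s)\sigma_3$. For $|\arg s|\le\frac34\pi$, Hankel's expansions \cite[Chapter 10]{DLMF} give
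\[
X(s)=(I+\OO(1/s))e^{sJ}X_\infty,\qquad X_\infty=\tfrac12(\sqrt3I+\sigma_1),\qquad2X_\infty\sigma_3X_\infty^t=\sigma_3 .
\]

Since $\sum\sin\theta_l=-4\prod\sin(\theta_l/2)$, near $0$ we can write $\varphi=(\lambda z^3+\bar\lambda\bar z^3)\beta$. Here $\lambda\ne0$, and $\beta=1+\OO(|z|^2)$ is smooth, positive and invariant under $z\mapsto\tau z$. Put
\[
t=\alpha\lambda z^3\beta,\qquad s=\alpha\bar\lambda\bar z^3\beta,\qquad\mathcal Y:=2X_0(s)(st)^{\sigma_3/3}\sigma_3X_0(t)^t\sigma_3,
\]
with the principal power of $st$. Then $\mathcal Y=e^{\alpha\varphi J}+\OO(1/|t|)$ for $|t|\ge1$. Indeed, by the parity of $X_0$ it suffices to check this when $|\arg\lambda z^3|\le\frac\pi2$, and there $\mathcal Y=2X(s)\sigma_3X(t)^t\sigma_3$. Differentiation gives
\[
\mathscr Q\mathcal Y=(\tfrac13\partial_{\bar z}\log s-m)\sigma_3\mathcal Y+(\partial_{\bar z}\log\beta)\big(t[\mathcal Y,J]+\tfrac13\mathcal Y\sigma_3\big).
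\]
Both scalar coefficients are $\OO(|z|)$, and $\det\mathcal Y=1$. So $\mathcal Y^{-1}\mathscr Q\mathcal Y$ is bounded for $|t|\ge1$. For $|t|\le1$ it is $\OO(|z||t|^{-1/3})=\OO(|\alpha|^{-1/3})$, because $X_0(0)$ is diagonal. For fixed $\alpha$ the rows of $\mathcal Y$ are $\OO(|z|)$ and $\OO(|z|^{-2})$, which gives the bound near $0$. We obtain $Y_0$ by joining $\mathcal Y$ to $e^{\alpha\varphi J}$ with a fixed radial cutoff.

In both models, away from $\Lambda$ we have $Y_0=e^{\alpha\varphi J}Z$ with $Z\to I$, and $ZR=\partial_{\bar z}Z-m\sigma_3e^{2\alpha\varphi J}Z$. This tends to $0$ in distributions by the Riemann--Lebesgue lemma. Since $R$ is bounded, it tends to $0$ weakly.
\end{proof}

\subsection{Exact solutions}

The remaining step is of the type used by Bukhgeim \cite{Bu} for oscillatory $\bar\partial$-systems. Consider continuous matrix functions $Z$ on $\CC/\Lambda$ with $Z(\omega z)=Z(z)$. Since $R(\omega z)=\omega R(z)$, the product $RZ$ has mean zero. So $\mathcal TZ:=\partial_{\bar z}^{-1}(RZ)$, with the mean zero inverse, defines an operator on this space.

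The map $\partial_{\bar z}^{-1}$ is compact from $L^\infty$ to continuous functions. By Lemma \ref{l:par}, $\mathcal T\to0$ strongly, and $\mathcal T$ maps the unit ball into a compact set independent of $\alpha$. Hence $\|\mathcal T^2\|\to0$. Therefore $Z:=(1+\mathcal T)^{-1}I=I+o(1)$ exists, is holomorphic in $\alpha$, and satisfies $\mathscr Q(Y_0Z)=0$.

Choose $v_\pm\ne0$ with $\sigma v_\pm=\pm v_\pm$, and put
\[
y_\pm:=\tfrac12(1\pm\mathscr C^3)Y_0Zv_\pm,\qquad\psi_\pm:=\diag(\rho,\wp/\rho)\,y_\pm .
\]
Away from $\Lambda$ we have $y_\pm=e^{\alpha\varphi J}v_\pm+o(1)$. The solutions $\psi_\pm$ are bounded near $\pm z_S$, so they extend across these points, and they are $\OO(|z|^{-2})$ near $0$. Thus they form an adapted pair.

At $z_S$ we have $\rho\ne0$ and $\wp/\rho=0$. So $\psi_\pm$ vanishes there exactly when the first component of $y_\pm(z_S)$ does. Up to constant factors and $o(1)$, these two components are
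\[
\cos4\pi\alpha\ \text{ and }\ \sin4\pi\alpha\quad\text{(scalar)},\qquad\cos4\pi\alpha\pm\sin4\pi\alpha\quad\text{(chiral)}.
\]
Multiplying by $e^{-4\pi i\alpha}$ and by suitable constants gives $d_\pm=\pm1+\varkappa e^{-8\pi i\alpha}+o(1)$. This is Proposition \ref{p:main} with $\gamma=\frac18$.\qed

\end{document}
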